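\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}

\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\HH{{\mathbf H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mm}[4]{\left(\begin{smallmatrix} #1 & #2\\ #3 & #4\end{smallmatrix}\right)}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[QUE via a sparse set of Hecke operators]{Quantum unique ergodicity on the modular surface via a sparse set of Hecke operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Maass cusp forms on the modular surface that are eigenfunctions of $k$ fixed Hecke operators $T_p$ can lose at most the fraction $3/(k+3)$ of their mass to the cusp. We deduce that quantum unique ergodicity holds for eigenfunctions of any infinite set of the $T_p$, however sparse, and that one Hecke operator is enough to retain a quarter of the mass. This strengthens the theorem of Lindenstrauss and Soundararajan and partially answers a question of Brooks and Lindenstrauss. The main step is an inequality, valid for all Maass cusp forms, that bounds the Fourier coefficients with highly divisible index.
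\end{abstract}

\maketitle

\section{Introduction}
We study escape of mass for Maass cusp forms on $X=\SL_2(\Z)\backslash\HH$ that are eigenfunctions of only some of the Hecke operators. The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{rs} predicts that the mass of a cusp form equidistributes on $X$ as its Laplace eigenvalue grows. For eigenfunctions of the full Hecke algebra, Lindenstrauss \cite{lin} proved that every limit measure is $c$ times the uniform probability measure, with $0\le c\le 1$, and Soundararajan \cite{sound} proved that $c=1$. The cuspidal spectrum of $X$ is expected to be simple, but the known bounds allow very large eigenspaces. It is therefore natural to ask how much of the Hecke algebra these theorems need.

For the first theorem, one operator suffices. This was proved by Brooks and Lindenstrauss \cite{bl} on compact congruence surfaces, and Shem-Tov \cite{st} extended their entropy bound to $\SL_n(\Z)\backslash\SL_n(\R)$. Brooks and Lindenstrauss ask at the end of their introduction whether one operator can also be used to rule out escape of mass, and the problem is recorded again in \cite{st}. Soundararajan's argument is an induction over scales that draws on all the primes in a dyadic interval at each scale, so it does not apply to a thin set of primes. Its extension to hyperbolic $4$-manifolds by de Faveri and Shem-Tov \cite{dfst} also concerns the full Hecke algebra. In another direction, Cohen, Li and Tao \cite{clt} have recently studied control of the mass in the cusp by the mass in a compact region, on general hyperbolic surfaces of finite area.

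In this paper we rule out escape of mass using any infinite set of primes, and we bound it explicitly using any nonempty finite set.

\subsection{The mass in the cusp}
By a \emph{normalized cusp form} we mean a Maass cusp form $\phi$ on $X$ of norm one for the measure $y^{-2}\,dx\,dy$. Write its Laplace eigenvalue as $\frac14+t^2$. It is classical that one can take $t$ real with $t>1$. For $Y\geq 1$, set
\[ M(\phi,Y)=\int_Y^\infty\int_0^1|\phi(x+iy)|^2\,\frac{dx\,dy}{y^2}.\]

\begin{theorem}\label{thm:main}
Let $S$ be a set of $k\geq1$ primes, and let $\epsilon>0$. There exists $Y=Y(S,\epsilon)$ such that
\[ M(\phi,Y)\le \frac{3}{k+3}+\epsilon\]
for every normalized cusp form $\phi$ that is an eigenfunction of $T_p$ for all $p\in S$.
\end{theorem}

We deduce this from an inequality in which no Hecke operator appears. Expand
\[\phi(x+iy)=\sqrt y\sum_{n\neq0}\rho(n)K_{it}(2\pi|n|y)e(nx),\qquad e(x)=e^{2\pi ix},\]
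and put
\[ w(n)=\frac{\pi|\rho(n)|^2}{4t\cosh\pi t},\qquad h(n)=\log\frac{t}{|n|}.\]
Write $a_+=\max(a,0)$. Given a finite set of primes $S$ and $0<\eta\le\frac14$, denote by $n_S$ the largest positive divisor of $n$ composed of primes in $S$, and define
\begin{equation}\label{eqn:L}
L(n)=(1-2\eta)\min\left(\log n_S,\ \eta^{-1}h(n)\right).
\end{equation}

\begin{theorem}\label{thm:key}
Let $S$ be a nonempty finite set of primes, and let $0<\eta\le\frac14$. There exists $H=H(S,\eta)>0$ such that every normalized cusp form satisfies
\begin{equation}\label{eqn:key}
2\sum_{n\neq0}w(n)\,(h(n)-H)_+\ +\ \sum_{n\neq 0}w(n)\,(L(n)-H)_+\ \le\ 1+6\eta.
\end{equation}
\end{theorem}

The first term of \eqref{eqn:key} is essentially $M(\phi,e^H)$. The content of the theorem is that the second term can be added at no cost.

\subsection{Overview of proof}
The following picture guides the argument. The $n$th Fourier mode of $\phi$ describes geodesics that rise to height about $t/|n|$ and come back down. They spend time about $2h(n)$ in the cusp, and $w(n)$ is the rate at which they carry mass out of it. A sum of modes whose indices are divisible by $m$ is periodic under $x\mapsto x+1/m$, so the corresponding geodesics leave the cusp evenly spread at scale $1/m$. For a further time $\log m$, very few of them can make another deep excursion. During that time they account for mass in the rest of $X$, and this mass is the second term of \eqref{eqn:key}.

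To make this precise, we replace $\phi$ by another unit vector $\phi_v$ in the representation that it generates. On low horocycles, the relevant Fourier modes of $\phi_v$ live on a thin set of nearly vertical tangent vectors. After removing short intervals around rationals of small denominator, this thin set injects into the unit tangent bundle of $X$ and avoids the cusp. Periodicity shows that the removal costs very little, and Theorem \ref{thm:key} follows from the Cauchy--Schwarz inequality.

The Hecke relations enter only at the end. They show that each prime of $S$ contributes to the second term of \eqref{eqn:key} at least about a third of the mass high in the cusp. That mass is therefore at most about $(1+k/3)^{-1}$.

\subsection{Applications}
Combining Theorem \ref{thm:main} with the results of Lindenstrauss \cite{lin} and Shem-Tov \cite{st} gives the following.

\begin{theorem}\label{thm:que}
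Let $S$ be a nonempty set of primes. Let $\phi_j$ be normalized cusp forms whose Laplace eigenvalues tend to infinity, each an eigenfunction of $T_p$ for all $p\in S$. Put $\mu_j=|\phi_j|^2y^{-2}\,dx\,dy$ and $\mu=\frac3\pi y^{-2}\,dx\,dy$.
\begin{enumerate}
\item If $S$ has $k$ elements, then every weak-$*$ limit of the $\mu_j$ is $c\mu$ for some $c$ with $\frac{k}{k+3}\le c\le1$.
\item If $S$ is infinite, then $\mu_j\to\mu$.
\end{enumerate}
\end{theorem}

For a single Hecke operator we obtain $c\geq\frac14$. We do not prove $c=1$ when $S$ is finite, so the question of Brooks and Lindenstrauss remains open in its original form. The next proposition shows that the finite case contains a multiplicity problem. Suppose that $E$ is a joint eigenspace of the Laplacian and the $T_p$, $p\in S$, on cusp forms. Define its harmonic dimension by
\[ d(E)=\sum_j\frac{|\rho_j(1)|^2}{\cosh \pi t},\]
where the sum is over an orthonormal basis of $E$. Up to a constant, this counts the Hecke eigenforms $u$ in $E$ with weight $L(1,\Sym^2u)^{-1}$.

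\begin{proposition}\label{prop:mult}
Suppose that $S$ has $k\geq 1$ elements. Then $d(E)\ll_S t/(\log t)^{k+1}$. If $c=1$ for all the limits in Theorem \ref{thm:que}(1), then $d(E)=o\left(t/(\log t)^{k+1}\right)$ as $t\to\infty$.
\end{proposition}

To our knowledge, the second estimate is not known for any finite $S$. It is the analogue, for joint eigenspaces, of improving the classical bound $O(t/\log t)$ for the multiplicity of a Laplace eigenvalue.

\subsection{Outline}
Section \ref{sec:fourier} sets up the Fourier expansion of the vectors $\phi_v$ and expresses their mass in the cusp through the $w(n)$. Theorem \ref{thm:key} is proved in Section \ref{sec:low}, and Theorem \ref{thm:main} in Section \ref{sec:hecke}. Section \ref{sec:que} contains the proofs of Theorem \ref{thm:que} and Proposition \ref{prop:mult}.

\section{Fourier expansions}\label{sec:fourier}
Throughout this section $\phi$ is a normalized cusp form, and implied constants are absolute.

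\subsection{Groups and coordinates}
Let $G=\PSL_2(\R)$ and $\Gamma=\PSL_2(\Z)$. We write
\[ n(x)=\mm{1}{x}{0}{1},\quad a(y)=\mm{y^{1/2}}{0}{0}{y^{-1/2}},\quad \bar n(s)=\mm{1}{0}{s}{1},\quad k(\theta)=\mm{\cos\theta}{-\sin\theta}{\sin\theta}{\cos\theta},\]
and $\Gamma_\infty=\{n(x):x\in\Z\}$. Give $G$ the Haar measure $y^{-2}\,dx\,dy\,d\theta$ in the coordinates $n(x)a(y)k(\theta)$, $0\le\theta<\pi$. Every element with nonzero lower right entry can be written uniquely as $n(x)a(y)\bar n(s)$. Since $\bar n(s)=n(x')a((1+s^2)^{-1})k(\arctan s)$ for some $x'$, the Haar measure in these coordinates is $y^{-2}\,dx\,dy\,ds$.

For $Y\geq1$, the set of $n(x)a(y)k(\theta)$ in $\Gamma_\infty\backslash G$ with $y>Y$ injects into $\Gamma\backslash G$. We denote its image by $\mathcal C(Y)$. Thus $\Gamma g\in\mathcal C(Y)$ exactly when the bottom row of $\gamma g$ has length less than $Y^{-1/2}$ for some $\gamma\in\Gamma$.

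\subsection{The line model}
We will choose vectors in an explicit model of the representation generated by $\phi$, as in the work of Bernstein and Reznikov \cite{br}. Let $G$ act unitarily on $L^2(\R)$ by
\[ (g\cdot v)(u)=|cu+d|^{-1+2it}\,v\left(\frac{au+b}{cu+d}\right),\qquad g^{-1}=\mm{a}{b}{c}{d}.\]
The functions
\[ v_\ell(u)=(1+u^2)^{-1/2+it}\left(\frac{u+i}{u-i}\right)^{\ell},\qquad \ell\in\Z,\]
transform under the $k(\theta)$ by distinct characters. They form an orthogonal basis, with $\|v_\ell\|^2=\pi$, and they satisfy
\begin{equation}\label{eqn:W}
Wv_\ell=-2i\ell\, v_\ell,\qquad W=(1+u^2)\frac{d}{du}+(1-2it)u.
\end{equation}
The operator $W$ is skew-symmetric.

The function $g\mapsto\phi(gi)$ has squared norm $\pi$ in $L^2(\Gamma\backslash G)$, and it generates an irreducible representation isomorphic to the one above; see \cite[Chapter 2]{bump}. Hence there is a $G$-equivariant isometry $v\mapsto\phi_v$ from $L^2(\R)$ into $L^2(\Gamma\backslash G)$ with $\phi_{v_0}(g)=\phi(gi)$.

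Put $\widehat v(\xi)=\int v(u)e(\xi u)\,du$. For $n\neq0$, the map $v\mapsto\widehat v(n)$ is a continuous Whittaker functional on the smooth vectors, and such a functional is unique up to a scalar \cite{shalika}. So there are numbers $c(n)$ such that
\begin{equation}\label{eqn:fourier}
\phi_v(n(x)a(y)g)=y^{1/2+it}\sum_{n\neq0}c(n)\,\widehat{g\cdot v}(ny)\,e(nx)
\end{equation}
for all smooth vectors $v$. The classical formula
\[\widehat{v_0}(\xi)=\frac{2\pi^{1/2-it}}{\Gamma(\frac12-it)}|\xi|^{-it}K_{it}(2\pi|\xi|)\]
gives $|\widehat{v_0}(\xi)|^2=4\cosh(\pi t)K_{it}(2\pi|\xi|)^2$, and therefore
\[ w(n)=\frac{\pi}{t}|c(n)|^2.\]
We will use the standard bound \cite[Theorem 3.2]{iwaniec}, which in this notation reads
\begin{equation}\label{eqn:iwaniec}
\sum_{0<|n|\le N}w(n)\ll1+\frac Nt.
\end{equation}

\subsection{Integrals over the cusp}
\begin{lemma}\label{lem:whittaker}
If $|\ell|\le t$ and $1\le|\xi|\le t$, then
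\[\frac t\pi\int_1^\infty|\widehat{v_\ell}(\xi y)|^2\,\frac{dy}y=2\log\frac t{|\xi|}+O(1).\]
\end{lemma}
\begin{proof}
Put $z=2\pi\xi y$. By Plancherel's theorem, the range $|z|\geq t/10$ contributes $O(1)$. We may thus assume $2\pi|\xi|<t/10$, and consider only $2\pi|\xi|\le|z|\le t/10$.

Write $z=\pm e^\tau$, with the sign of $\xi$, and set $F(\tau)=e^{it\tau}\widehat{v_\ell}(z/2\pi)$. The Fourier transform of \eqref{eqn:W} is the equation $zf''+(1+2it)f'-(z-2\ell)f=0$ for $f(z)=\widehat{v_\ell}(z/2\pi)$. Equivalently,
\[ F''+qF=0,\qquad q=t^2+2\ell z-z^2.\]
As $q\to-\infty$ when $\tau\to+\infty$, the solutions that are square integrable at $+\infty$ form a space of dimension at most one. Both $F$ and $\overline F$ lie in it, so $F$ is a constant multiple of a real function. When $\tau\to-\infty$, the coefficient $q$ tends exponentially to $t^2$. Hence
\[F(\tau)=Ae^{-it\tau}+Be^{it\tau}+o(1),\qquad |A|=|B|,\]
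and this asymptotic formula may be differentiated.

We next find $|A|$. The difference between $v_\ell$ and the homogeneous distribution $|u|^{-1+2it}$ is a compactly supported distribution plus an integrable function, so its Fourier transform is continuous. The Fourier transform of $|u|^{-1+2it}$ is $\pi^{1/2-2it}\Gamma(it)\Gamma(\frac12-it)^{-1}|\cdot|^{-2it}$. It follows that $|A|^2=\pi t^{-1}\coth\pi t$.

Let $\mathcal E=|F'|^2+q|F|^2$. Its limit at $-\infty$ is $\mathcal E_0=4t^2|A|^2=4\pi t\coth\pi t$. For $|z|\le t/10$ we have $q\geq t^2/2$, $q=t^2+O(t|z|)$ and $q'=O(t|z|)$. Since $\mathcal E'=q'|F|^2=O(\mathcal E|z|/t)$, we obtain $\mathcal E=\mathcal E_0(1+O(|z|/t))$ in this range. Consequently
\[\left(\re \overline FF'\right)'=\mathcal E-2q|F|^2=\mathcal E_0-2t^2|F|^2+O(\mathcal E_0|z|/t),\qquad \overline FF'=O(\mathcal E_0/t).\]
Integrating in $\tau$ over $2\pi|\xi|\le|z|\le t/10$ gives
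\[\frac t\pi\int|F|^2\,d\tau=2\coth(\pi t)\left(\log\frac t{|\xi|}+O(1)\right).\]
This proves the lemma, because $\log(t/|\xi|)\le\log t$ and $\coth\pi t=1+O(e^{-2\pi t})$.
\end{proof}

\begin{proposition}\label{prop:cusp}
There is an absolute constant $C_0>0$ such that, for all $Y\geq1$,
\begin{equation}\label{eqn:M}
2\sum_nw(n)(h(n)-\log Y-C_0)_+\le M(\phi,Y)\le2\sum_nw(n)(h(n)-\log Y+C_0)_++O(e^{-Y}).
\end{equation}
Moreover, if $v=\sum_\ell\alpha_\ell v_\ell$ is a smooth vector, then
\begin{equation}\label{eqn:Mv}
\int_{\mathcal C(Y)}|\phi_v|^2\geq2\Big(\sum_{|\ell|\le t}\pi|\alpha_\ell|^2\Big)\sum_nw(n)(h(n)-\log Y-C_0)_+.
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eqn:fourier} and orthogonality in $\theta$ and $x$,
\[\int_{\mathcal C(Y)}|\phi_v|^2=\sum_\ell\pi|\alpha_\ell|^2\sum_nw(n)\cdot\frac t\pi\int_1^\infty|\widehat{v_\ell}(nYy)|^2\,\frac{dy}y.\]
The inner sum for $\ell=0$ is $M(\phi,Y)$. We apply Lemma \ref{lem:whittaker} to the terms with $|\ell|\le t$ and $|n|Y\le t$. Since all terms are nonnegative, this proves both lower bounds.

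For the upper bound it remains to treat $\ell=0$ and $|n|Y>t$. As $|K_{it}|\le K_0$, we have $|\widehat{v_0}(\xi)|^2\ll e^{-3\pi|\xi|}$ for $|\xi|\geq t$. By \eqref{eqn:iwaniec}, $t\,w(n)\ll t+|n|\ll|n|Y$. So these terms contribute $\ll\sum_n|n|Ye^{-3\pi|n|Y}\ll e^{-Y}$.
\end{proof}

Taking $Y=1$ in \eqref{eqn:M} and $N=t$ in \eqref{eqn:iwaniec}, we find
\begin{equation}\label{eqn:apriori}
\sum_nw(n)\,h(n)_+\ll1.
\end{equation}

\section{Calculation on low horocycles}\label{sec:low}
In this section we prove Theorem \ref{thm:key}. Fix $S$ and $\eta$, and let $k=|S|$. Also fix a function $v\in C_c^\infty(\R)$ supported in $(-\eta,\eta)$ with $\|v\|=1$. This function is independent of $\phi$, and it is a smooth vector of the line model for every $t$. Implied constants in this section may depend on $S$, $\eta$ and $v$. They do not depend on $\phi$, or on the parameter $Y_0$ introduced below.

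\subsection{The test vector}
The first lemma says that $\phi_v$ has nearly as much mass in the cusp as $\phi$.

\begin{lemma}\label{lem:vcusp}
If $t$ is sufficiently large in terms of $\eta$ and $v$, then for all $Y\geq1$,
\[\int_{\mathcal C(Y)}|\phi_v|^2\geq2(1-\eta)\sum_nw(n)(h(n)-\log Y-C_0)_+.\]
\end{lemma}
\begin{proof}
Write $v=\sum\alpha_\ell v_\ell$, so that $\sum\pi|\alpha_\ell|^2=1$. By \eqref{eqn:W} and the support condition,
\[\sum_\ell4\ell^2\pi|\alpha_\ell|^2=\|Wv\|^2\le(2\eta t+O(1))^2.\]
Thus $\sum_{|\ell|>t}\pi|\alpha_\ell|^2\le(\eta+O(1/t))^2\le\eta$ for large $t$. Now apply \eqref{eqn:Mv}.
\end{proof}

We now turn to the coordinates $(x,y,s)$. For $|s|\le1$, put
\[ V(\xi,s)=\widehat{\bar n(s)\cdot v}(\xi)=\int b(s,u)\,e^{2it\log(1-su)}e(\xi u)\,du,\qquad b(s,u)=\frac1{1-su}\,v\left(\frac u{1-su}\right).\]
The amplitude $b$ is smooth, independent of $t$, and supported in $|u|<\frac13$. For $0<r\le\frac12$, define
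\[ J(\xi,r)=\frac t\pi\int_{-r}^r|V(\xi,s)|^2\,ds.\]

\begin{lemma}\label{lem:J}
The following estimates hold.
\begin{enumerate}
\item $J(\xi,r)\ll1$.
\item If $|\xi|\le tr/10$, then $J(\xi,r)=1+O\left(r+(tr)^{-1}\right)$.
\item If $|\xi|\geq tr$, then $J(\xi,r)\ll_At|\xi|^{-A}$ for every $A>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a smooth function $\psi$ with $0\le\psi\le1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. We first evaluate
\[J_\psi(\xi)=\frac t\pi\int\psi(s)|V(\xi,s)|^2\,ds.\]
Open the square as an integral over $u$ and $u'$. We have
\[\log(1-su)-\log(1-su')=-(u-u')\sigma,\qquad\sigma=\int_0^1\frac{s\,d\vartheta}{1-s(u'+\vartheta(u-u'))}.\]
For $|s|\le1$ and $|u|,|u'|\le\frac13$, one has $\partial\sigma/\partial s\geq\frac9{16}$. At $s=0$, one has $\sigma=0$ and $\partial\sigma/\partial s=1$. We change variables from $(s,u,u')$ to $(\sigma,z,u')$, where $z=u-u'$, and integrate out $u'$. This gives
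\[J_\psi(\xi)=\frac t\pi\iint B(\sigma,z)\,e\big(z(\xi-t\sigma/\pi)\big)\,dz\,d\sigma=\int\widehat B\left(\frac{\pi(\xi-\zeta)}t,\zeta\right)d\zeta.\]
Here $B\in C_c^\infty(\R^2)$ is independent of $t$ and $\xi$, it satisfies $B(0,0)=\|v\|^2=1$, and $\widehat B$ is its Fourier transform in the second variable. Since $\widehat B$ is a Schwartz function and $\int\widehat B(0,\zeta)\,d\zeta=B(0,0)$, we conclude that
\[J_\psi(\xi)\ll1\qquad\text{and}\qquad J_\psi(\xi)=1+O\left(\frac{1+|\xi|}t\right).\]
The first bound proves (1).

The phase in the integral defining $V$ has derivative $2\pi\xi-2ts/(1-su)$, and $\frac23\le1-su\le\frac43$. Suppose that $|\xi|\le tr/10$ and $r\le|s|\le1$. Then this derivative is at least $(\frac32-\frac\pi5)t|s|$ in absolute value, and the second derivative is $O(t|s|)$. One integration by parts gives $V\ll(t|s|)^{-1}$. Hence $J_\psi(\xi)-J(\xi,r)\ll(tr)^{-1}$, which proves (2).

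Finally, suppose that $|\xi|\geq tr$ and $|s|\le r$. Then the derivative is at least $(2\pi-3)|\xi|$ in absolute value, and each higher derivative is $O(|\xi|)$. Repeated integration by parts proves (3).
\end{proof}

\subsection{Two elementary lemmas}
Let $Y_0\geq4$ be a parameter, and define
\[\mathcal Z=\left\{n(x)a(y)\bar n(s)\ :\ x\in\R/\Z,\ 0<y\le Y_0^{-1},\ |s|\le y^{1+\eta}\right\}\subset\Gamma_\infty\backslash G.\]
For $0<y\le Y_0^{-1}$, let $\mathcal B(y)$ be the set of $x\in\R/\Z$ for which there are integers $c,d$ with either
\begin{equation}\label{eqn:bad1}
1\le c\le2/\sqrt{yY_0},\qquad|cx+d|\le\sqrt{y/Y_0},
\end{equation}
or, for some $\omega\geq y$ of the form $\omega=2^{-j}Y_0^{-1}$ with $j\in\Z_{\geq0}$,
\begin{equation}\label{eqn:bad2}
1\le c\le2\omega^\eta\sqrt{\omega/y},\qquad|cx+d|\le\sqrt{2y/\omega}.
\end{equation}
Denote by $\mathcal Z^*$ the subset of $\mathcal Z$ on which $x\notin\mathcal B(y)$.

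\begin{lemma}\label{lem:inject}
The set $\mathcal B(y)$ is the image of finitely many intervals of $\R$, each of length at least $y$, whose lengths have sum $O(Y_0^{-\eta})$. The map $\mathcal Z^*\to\Gamma\backslash G$ is injective, and its image is disjoint from $\mathcal C(Y_0)$.
\end{lemma}
\begin{proof}
For fixed $c$, a condition $|cx+d|\le\beta$ defines $c$ intervals modulo $1$, each of length $2\beta/c$. The intervals in \eqref{eqn:bad1} therefore have length at least $y$, and total length at most $4/Y_0$. For a given $\omega$, the intervals in \eqref{eqn:bad2} have length at least $\sqrt2\,y\,\omega^{-1-\eta}\geq y$, and total length at most $4\sqrt2\,\omega^\eta$. Summing over $\omega$ proves the first statement.

Let $g=n(x)a(y)\bar n(s)$ lie in $\mathcal Z$, and let $\gamma\in\Gamma$ have bottom row $(c,d)$ with $c\geq0$. The bottom row of $\gamma g$ is
\[ y^{-1/2}(cy+s\kappa,\ \kappa),\qquad\kappa=cx+d.\]
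Suppose that this row has length less than $Y_0^{-1/2}$. Then $|\kappa|\le\sqrt{y/Y_0}<1$, so $c\neq0$. Also $cy\le|cy+s\kappa|+|\kappa|\le2\sqrt{y/Y_0}$. Thus \eqref{eqn:bad1} holds, and $g\notin\mathcal Z^*$. This shows that the image of $\mathcal Z^*$ avoids $\mathcal C(Y_0)$.

Now suppose that $g$ and $\gamma g=n(x')a(y')\bar n(s')$ are distinct points of $\mathcal Z$, so that $c\geq1$. By symmetry we may assume $y'\geq y$. Comparing bottom rows gives $y'=y/\kappa^2$ and $s'=s+cy/\kappa$. Hence
\[ c|\kappa|y'=|s'-s|\le2(y')^{1+\eta}.\]
Choose $\omega=2^{-j}Y_0^{-1}$ with $\omega/2<y'\le\omega$. Then $\sqrt{y/\omega}\le|\kappa|\le\sqrt{2y/\omega}$ and $c|\kappa|\le2\omega^\eta$. Thus \eqref{eqn:bad2} holds, and again $g\notin\mathcal Z^*$.
\end{proof}

\begin{lemma}\label{lem:periodic}
Let $0<y<1$, and let $f(x)=\sum_nb_ne(nx)$ be a finite sum over nonzero integers $n$ satisfying $(1-2\eta)\log n_S\geq\log(1/y)$. Then, for every interval $I$ of length at least $y$,
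\[\int_I|f(x)|^2\,dx\ll|I|\int_0^1|f(x)|^2\,dx.\]
\end{lemma}
\begin{proof}
Put $D=\log(1/y)$ and $N=\lceil k/\eta\rceil$. Sort the integers $n$ into at most $(N+1)^k$ classes according to the values
\[ j_p=\min\left(N,\left\lfloor\frac{N\ord_p(n)\log p}D\right\rfloor\right),\qquad p\in S.\]
Every $n$ in a given class is divisible by $m=\prod_{p\in S}p^{\lceil j_pD/(N\log p)\rceil}$, and $\log m\geq\frac DN\sum_pj_p$. We claim that $m\geq1/y$ if the class is nonempty. This is clear if some $j_p$ equals $N$. Otherwise, for $n$ in the class,
\[\log m\geq\log n_S-\frac{kD}N\geq\frac D{1-2\eta}-\eta D\geq D.\]

The part $f_0$ of $f$ coming from one class therefore has period $1/m\le|I|$. Hence $\int_I|f_0|^2\le2|I|\int_0^1|f_0|^2$. The different parts are orthogonal on $[0,1]$, so the Cauchy--Schwarz inequality gives the lemma with the constant $2(N+1)^k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}
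We will first choose $Y_0$ large in terms of $S$, $\eta$ and $v$, and then take $H\geq\log Y_0+C_0$. Note that $h(n)\le\log t$. If $L(n)>0$, then $|n|<t$, so that
\begin{equation}\label{eqn:Lmax}
L(n)\le(1-2\eta)\log t.
\end{equation}
The left side of \eqref{eqn:key} thus vanishes unless $t>e^H$. By enlarging $H$, we may assume that $t$ is as large as we please in terms of $S$, $\eta$, $v$ and $Y_0$.

By \eqref{eqn:fourier}, on $\mathcal Z$ we have $\phi_v=\sum_nW_n$, where
\[ W_n(n(x)a(y)\bar n(s))=c(n)\,y^{1/2+it}\,V(ny,s)\,e(nx).\]
For fixed $y$ and $s$, these functions of $x$ are orthogonal. Put $r(y)=y^{1+\eta}$. Then
\begin{equation}\label{eqn:Wn}
\frac1{y^2}\int_{-r(y)}^{r(y)}\int_0^1|W_n|^2\,dx\,ds=\frac{w(n)\,J(ny,r(y))}y.
\end{equation}
Let $\mathcal Z_1$ be the part of $\mathcal Z$ on which $y\geq t^{-1+2\eta}$. On $\mathcal Z_1$ we have $tr(y)\geq t^\eta$ and $r(y)\le Y_0^{-1}$.

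We begin with the crude bound
\begin{equation}\label{eqn:crude}
\int_{\mathcal Z_1}|\phi_v|^2=\sum_nw(n)\int_{t^{-1+2\eta}}^{1/Y_0}J(ny,r(y))\,\frac{dy}y\ll1.
\end{equation}
To prove it, first consider the pairs $(n,y)$ with $|n|\geq ty^\eta$. For these, $|ny|\geq tr(y)\geq t^\eta$ and $|ny|\geq|n|/t$. Lemma \ref{lem:J}(3) then gives $J(ny,r(y))\ll t^{-1}|n|^{-3}$, and by \eqref{eqn:iwaniec} these pairs contribute $O(1)$. The remaining pairs have $0<\log(1/y)<h(n)/\eta$. By Lemma \ref{lem:J}(1) and \eqref{eqn:apriori}, they contribute $\ll\sum_nw(n)h(n)_+\ll1$.

Now define a function on $\mathcal Z$ by
\[\Psi(n(x)a(y)\bar n(s))=\sum_{n\,:\,L(n)\geq\log(1/y)}W_n(n(x)a(y)\bar n(s)).\]
The sum is finite, and by \eqref{eqn:Lmax} the function $\Psi$ is supported in $\mathcal Z_1$. We estimate its norm $\|\Psi\|$ in $L^2(\mathcal Z)$ from both sides.

Suppose that $n$ occurs in the sum at height $y$. By \eqref{eqn:L}, we have $\eta\log(1/y)\le(1-2\eta)h(n)$, and in particular $h(n)\geq\eta\log Y_0$. Hence, for large $Y_0$,
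\[\frac{|ny|}{tr(y)}=e^{-h(n)}y^{-\eta}\le e^{-2\eta h(n)}\le Y_0^{-2\eta^2}\le\frac1{10}.\]
Lemma \ref{lem:J}(2) gives $J(ny,r(y))=1+O(Y_0^{-1}+t^{-\eta})$, which is at least $1-\eta$ when $Y_0$ and $t$ are large. By \eqref{eqn:Wn},
\begin{equation}\label{eqn:lower}
\|\Psi\|^2\geq(1-\eta)\sum_nw(n)(L(n)-\log Y_0)_+.
\end{equation}

For the upper bound, fix $y$ and $s$. As a function of $x$, $\Psi$ satisfies the hypothesis of Lemma \ref{lem:periodic}. We apply that lemma to each of the intervals in Lemma \ref{lem:inject} and integrate over $y$ and $s$, obtaining
\begin{equation}\label{eqn:badmass}
\int_{\mathcal Z\setminus\mathcal Z^*}|\Psi|^2\ll Y_0^{-\eta}\|\Psi\|^2.
\end{equation}
By orthogonality in $x$, we have $\|\Psi\|^2=\int_{\mathcal Z_1}\phi_v\overline\Psi$. Split this integral into its parts inside and outside $\mathcal Z^*$. The Cauchy--Schwarz inequality, together with \eqref{eqn:crude} and \eqref{eqn:badmass}, gives
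\[\|\Psi\|^2\le\Big(\int_{\mathcal Z^*}|\phi_v|^2\Big)^{1/2}\|\Psi\|+O(Y_0^{-\eta/2})\|\Psi\|.\]
Take $Y_0$ so large that the $O$-term is at most $\eta$. Since $\phi_v$ has norm one on $\Gamma\backslash G$, Lemma \ref{lem:inject} shows that $\int_{\mathcal Z^*}|\phi_v|^2\le1-\int_{\mathcal C(Y_0)}|\phi_v|^2$. Therefore
\[\int_{\mathcal C(Y_0)}|\phi_v|^2+\|\Psi\|^2\le1+3\eta.\]
By Lemma \ref{lem:vcusp} and \eqref{eqn:lower}, the left side of \eqref{eqn:key} is at most $(1+3\eta)/(1-\eta)\le1+6\eta$. \qed

\section{Calculation with the Hecke relations}\label{sec:hecke}
We now compare the two sums in \eqref{eqn:key} for an eigenfunction of the $T_p$, $p\in S$.

\begin{theorem}\label{thm:hecke}
Let $S$ be a set of $k\geq1$ primes, let $0<\eta\le1/(12k)$, and let $H>0$. There exists $H'=H'(S,\eta,H)\geq H$ such that
\[\sum_nw(n)(L(n)-H)_+\geq k\left(\frac23-8k\eta\right)\sum_nw(n)(h(n)-H')_+\]
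for every normalized cusp form that is an eigenfunction of $T_p$ for all $p\in S$.
\end{theorem}

\subsection{One prime}
Suppose that $T_p\phi=\lambda\phi$. With the usual normalization, $\lambda$ is real and $\lambda\rho(n)=\rho(pn)+\rho(n/p)$, where $\rho$ vanishes off the integers. Define $\lambda_0=1$, $\lambda_1=\lambda$, and $\lambda_{j+1}=\lambda\lambda_j-\lambda_{j-1}$. Then
\begin{equation}\label{eqn:mult}
w(p^jn)=\lambda_j^2\,w(n)\qquad\text{if }p\nmid n.
\end{equation}
The next lemma is uniform in $\lambda$, so we need no bound towards the Ramanujan conjecture.

\begin{lemma}\label{lem:mean}
As $N\to\infty$, uniformly in $\lambda\in\R$,
\[\sum_{j=0}^Nj\lambda_j^2\geq\left(\frac25-o(1)\right)N\sum_{j=0}^N\lambda_j^2.\]
\end{lemma}
\begin{proof}
Put $Q=\sum j\lambda_j^2/(N\sum\lambda_j^2)$. Changing the sign of $\lambda$ does not affect $Q$, so we take $\lambda\geq0$. If $\lambda\geq2$, then the $\lambda_j$ are positive and increasing, and $Q\geq\frac12$.

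Otherwise $\lambda=2\cos\theta$ with $0<\theta\le\pi/2$, and $\lambda_j=\sin((j+1)\theta)/\sin\theta$. It suffices to prove $\lim Q\geq\frac25$ along any sequence of pairs $(N,\theta)$ with $N\to\infty$ and $N\theta\to x\in[0,\infty]$. If $x=\infty$, then the partial sums of $\cos(2(j+1)\theta)$ are $O(1/\theta)=o(N)$, and partial summation gives $Q\to\frac12$. If $x=0$, then $\lambda_j\sim j+1$ uniformly for $j\le N$, and $Q\to\frac34$. If $0<x<\infty$, then the sums are Riemann sums, and
\[Q\to\frac{\int_0^xz\sin^2z\,dz}{x\int_0^x\sin^2z\,dz}.\]
A direct integration gives
\[5\int_0^xz\sin^2z\,dz-2x\int_0^x\sin^2z\,dz=\frac14\left(x^2-3x\sin2x+5\sin^2x\right),\]
and we must check that this is nonnegative. That is clear for $x\geq3$, and also for $\pi/2\le x\le\pi$, where $\sin2x\le0$. For $x\le\pi/2$ we have $x\cos x\le\sin x\le x$, so $3x\sin2x\le6\sin^2x\le x^2+5\sin^2x$.
\end{proof}

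\begin{proof}[Proof of Theorem \ref{thm:hecke}]
For $p\in S$, set
\[L_p(n)=(1-2\eta)\min\left(\ord_p(n)\log p,\ \frac{h(n)}{k\eta}\right).\]
Then $L(n)\geq\sum_pL_p(n)$. The $L_p(n)$ are all nonnegative if $h(n)\geq0$, and all negative otherwise. In either case $(L(n)-H)_+\geq\sum_p(L_p(n)-H)_+$. By \eqref{eqn:mult}, it is enough to prove that
\begin{equation}\label{eqn:oneprime}
\sum_{j\geq0}\lambda_j^2\,(L_p(p^jn)-H)_+\geq\left(\frac23-8k\eta\right)\sum_{j\geq0}\lambda_j^2\,(h(p^jn)-H')_+
\end{equation}
for each $p\in S$ and each $n$ prime to $p$.

Put $R=h(n)$, so that $h(p^jn)=R-j\log p$. We may assume $R>H'$, since otherwise the right side vanishes. Let $N=\lfloor(1-k\eta)R/\log p\rfloor$. If $j>N$ and $h(p^jn)>0$, then both $j\log p$ and $h(p^jn)/(k\eta)$ are at least $2h(p^jn)$. Thus $L_p(p^jn)\geq h(p^jn)$, and the terms with $j>N$ satisfy \eqref{eqn:oneprime} one at a time.

If $j\le N$, then $h(p^jn)\geq k\eta R$, and so $L_p(p^jn)=(1-2\eta)j\log p$. Write
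\[\Lambda=\sum_{j=0}^N\lambda_j^2,\qquad\sum_{j=0}^N\lambda_j^2\,j\log p=\beta R\Lambda.\]
Take $H'$ large in terms of $S$, $\eta$ and $H$. Then $H\le\eta R$, and Lemma \ref{lem:mean} gives $\frac25-k\eta\le\beta\le1$. Hence
\begin{align*}
\sum_{j=0}^N\lambda_j^2\,(L_p(p^jn)-H)_+&\geq\big((1-2\eta)\beta-\eta\big)R\Lambda\geq\left(\frac25-4k\eta\right)R\Lambda,\\
\sum_{j=0}^N\lambda_j^2\,(h(p^jn)-H')_+&\le(1-\beta)R\Lambda\le\left(\frac35+k\eta\right)R\Lambda.
\end{align*}
Since $0\le(\frac23-8k\eta)(\frac35+k\eta)\le\frac25-4k\eta$, this proves \eqref{eqn:oneprime}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $0<\eta\le1/(12k)$. Take $H$ from Theorem \ref{thm:key}, and then $H'$ from Theorem \ref{thm:hecke}. Put $\Sigma=2\sum_nw(n)(h(n)-H')_+$. As $H'\geq H$, the two theorems give
\[\left(1+\frac k3-4k^2\eta\right)\Sigma\le1+6\eta.\]
By \eqref{eqn:M}, we have $M(\phi,Y)\le\Sigma+O(e^{-Y})$ whenever $\log Y\geq H'+C_0$. The theorem follows on taking $\eta$ small in terms of $k$ and $\epsilon$, and then $Y$ large. \qed

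\section{Quantum limits}\label{sec:que}
To deduce Theorem \ref{thm:que}, we use three known results. Let $A$ be the diagonal subgroup of $G$, and fix a prime $p$.
\begin{itemize}
\item \emph{Microlocal lift} (Zelditch \cite{zel}, Wolpert \cite{wolpert}, Lindenstrauss \cite{linHH,lin}). If $\phi_j$ are normalized cusp forms with eigenvalues tending to infinity, then there are smooth unit vectors $\Phi_j$, lying in the subrepresentations of $L^2(\Gamma\backslash G)$ generated by the $\phi_j$, with the following property. Any weak-$*$ limit of the measures $|\Phi_j|^2dg$ is $A$-invariant, and projects to the limit of the $\mu_j$ along the same subsequence.
\item \emph{Entropy and recurrence.} Let $\nu$ be an $A$-invariant probability measure on $\Gamma\backslash G$ that is a positive multiple of a weak-$*$ limit of measures $|\Phi_j|^2dg$, where the $\Phi_j$ are continuous $T_p$-eigenfunctions of norm one. Then almost every ergodic component of $\nu$ has positive entropy \cite[Theorem 1.1]{st}, and $\nu$ is $T_p$-recurrent \cite[Theorem 8.1]{lin}.
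\item \emph{Measure rigidity} \cite[Theorem 1.1]{lin}. An $A$-invariant, $T_p$-recurrent probability measure on $\Gamma\backslash G$, almost all of whose ergodic components have positive entropy, is the Haar probability measure.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:que}]
Suppose that $S$ has $k$ elements, and let $\mu_\infty$ be a weak-$*$ limit of the $\mu_j$, of total mass $c\le1$. The complement in $X$ of the region $y>Y$ is compact, so Theorem \ref{thm:main} gives $c\geq k/(k+3)$.

Pass to a further subsequence along which the measures $|\Phi_j|^2dg$ converge, and write the limit as $c\nu$. Then $\nu$ is an $A$-invariant probability measure. Choose $p\in S$. Since $T_p$ commutes with the action of $G$, each $\Phi_j$ is an eigenfunction of $T_p$. By the results above, $\nu$ is the Haar probability measure, and hence $\mu_\infty=c\mu$. This proves (1).

If $S$ is infinite, we apply (1) to subsets of $S$ of every finite size. This shows that $\mu$ is the only weak-$*$ limit of the $\mu_j$, which proves (2).
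\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mult}]
We may assume that $t$ is large in terms of $S$. The linear form $\phi\mapsto\rho(1)$ on $E$ has squared norm $d(E)\cosh\pi t$. So $E$ contains a normalized cusp form $\phi$ with $w(1)=\pi d(E)/(4t)$.

For each $p\in S$, the recursion defining the $\lambda_j$ gives $\lambda_j^2-\lambda_{j-1}\lambda_{j+1}=1$, and so $\lambda_{j-1}^2+\lambda_j^2+\lambda_{j+1}^2\geq1$. Summing \eqref{eqn:mult} over the integers $\prod_{p\in S}p^{j_p}$ with every $p^{j_p}\le t^{1/(3k)}$, we get
\[\sum_{1\le n\le t^{1/3}}w(n)\gg_Sw(1)(\log t)^k.\]
The lower bound in \eqref{eqn:M} now yields
\[M(\phi,t^{1/3})\gg_S\frac{d(E)(\log t)^{k+1}}t.\]
The left side is at most $1$, which proves the first statement. If no sequence of joint eigenfunctions loses mass, then the left side tends to $0$ as $t\to\infty$, which proves the second.
\end{proof}

\end{document}
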